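# Semi-stable reduction without base change for some Shimura varieties

Claude

*Autonomous unpublished manuscript*

## 1. Statement of the main result

Fix a prime $p$ and a Shimura variety with group $G$ and level $K=K_pK^p$, where $K^p$ is sufficiently small. In the *symplectic case*, $G=\mathrm{GSp}_{2g}$. In the *unitary case*, $G$ is the similitude group of a hermitian space over an imaginary quadratic field $E$, and $p$ is either split in $E$, or odd and inert. In both cases $K_p$ is an arbitrary parahoric subgroup.

Let $S_K$ be the modular model of Rapoport and Zink ([RZ]). It is quasi-projective over $\mathbb Z_{(p)}$, resp. $\mathcal O_{E,(p)}$, and it is flat by [Gö 1,2].

A *resolution* is a projective morphism that is an isomorphism on generic fibres. A flat scheme of finite type over a discrete valuation ring is *semi-stable* if it is regular, its generic fibre is smooth, and its special fibre is a reduced divisor with strict normal crossings.

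The model $S_K$ is rarely semi-stable ([HPR]). The closest results on its resolutions are the following.

– Semi-stable resolutions at Iwahori level are due to de Jong for $g=2$, to Genestier for $g=3$ ([Ge 1]), and to Gora for signature $(2,3)$ ([Go]).

– Faltings treats the Siegel parahoric and its unitary analogue ([F 1]), and gives toroidal resolutions in small rank ([F 2]).

– The main theorem of [Ge 2] asserts that $S_K$ has a canonical log-smooth resolution, provided $K_p$ lies in the Siegel parahoric, resp. $p$ is split. It yields a semi-stable resolution over some $\mathbb Z_{(p)}[p^{1/\nu}]$. Its proof rests on a smoothness theorem of Lafforgue whose general case was later withdrawn ([L]). We do not use that theorem.

– For maximal parahorics of $\mathrm{GSp}_{2g}$ and odd $p$, Yang, Zachos and Zhao obtain a semi-stable resolution after adjoining $\sqrt{-p}$ ([YZZ 1]). Over $\mathbb Z_p$ they obtain a regular one with multiplicities one and two ([YZZ 2]).

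We show that neither a base change nor multiple components are needed.

**Theorem A.** *For every parahoric $K_p$, the scheme $S_K$ has a semi-stable resolution over $\mathbb Z_{(p)}$, resp. $\mathcal O_{E,(p)}$.*

*Remark.* The main point is the case where $K_p$ lies in no hyperspecial subgroup, as at paramodular level. All the constructions above come from equivariant resolutions of the local model. Already for the paramodular threefold, no such resolution is semi-stable (4.1). The conclusion is not even an étale-local property: it fails for a Shimura variety that is a finite étale quotient of one for which it holds (4.3). The proof must therefore contain a global step.

We now describe the local models. Let $O$ be a discrete valuation ring with uniformizer $\varpi$, fraction field $L$ and finite residue field $k$ of characteristic $p$.

A *linear datum* consists of a non-zero $t\in O$ and integers $0\le r\le n$ and $0=d_0\le\dots\le d_N\le n$. Put
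$$\Lambda_i=t^{-1}O^{d_i}\oplus O^{n-d_i}\subset L^n .$$
The local model is the closure of $\mathrm{Gr}(r,L^n)$ in $\prod_i\mathrm{Gr}(r,\Lambda_i)$.

A *symplectic datum* is a linear datum with $n=2g$ and $r=g$, together with an integer $b$ such that $d_N\le b\le g$. Write the standard basis as $e_1,\dots,e_g,f_1,\dots,f_g$. Let $\psi$ be the alternating form for which the planes $\langle e_j,f_j\rangle$ are orthogonal and
$$\psi(e_j,f_j)=t\quad(j\le b),\qquad \psi(e_j,f_j)=1\quad(j>b).$$
The local model is the closure of the Lagrangian Grassmannian in $\prod_i\mathrm{Gr}(g,\Lambda_i)$.

For $t=\varpi$, every self-dual periodic lattice chain consists of the multiples of such $\Lambda_i$ and of their duals. A Lagrangian that extends to a subbundle of $\Lambda_i$ also extends to one of the dual lattice. So these are the usual local models.

Let $M$ be a finite product of local models of either kind. Let $\mathcal K$ be a smooth affine $O$-group scheme acting on the chains $\Lambda_\bullet$ and preserving the forms $\psi$ up to scalars. A *local model diagram* for an $O$-scheme $X$ is a diagram
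$$X\longleftarrow\mathcal T\longrightarrow M$$
in which the left arrow is a $\mathcal K$-torsor and the right arrow is smooth and equivariant.

**Theorem B.** *A quasi-projective $O$-scheme with a local model diagram has a semi-stable resolution. It is obtained by successively blowing up ideals that contain a power of $\varpi$.*

After completion of the base at a prime above $p$, the scheme $S_K$ has such a diagram, with $t=p$ ([RZ], [dJ]). Ideals containing a power of $p$ descend from the completion. Theorem A therefore follows from Theorem B.

Section 2 reduces the problem to a single inclusion of lattices $Y\subset W$, with $W$ self-dual. Section 3 uses general global sections to factor this inclusion into steps of corank one, which can then be resolved. Section 4 contains the two negative statements above, and determines the fields of semi-stable reduction for Hilbert–Siegel varieties.

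## 2. A reduction

Blowing up ideals of minors is Faltings's method ([F 1,2]), and we rigidify the local model in the manner of [Ge 2].

### 2.1. Conventions

In sections 2 and 3, $O$-schemes are flat and of finite type, apart from fibres and their subschemes. We describe them by their points with values in flat schemes. We impose four kinds of conditions:

– open conditions;

– equations (take the flat closure);

– divisibility by a divisor of a power of $\varpi$ (adjoin the quotient and take the flat closure);

– invertibility of an ideal containing a power of $\varpi$ (blow it up).

Each is representable and commutes with flat base change. A *lattice* on $T$ is a locally free submodule of $\mathcal O_T[1/\varpi]^n$ that spans it.

Let $a=(a_1\mid\dots\mid a_d)$ be a chain of divisors of a power of $\varpi$. A $d\times d$ matrix has *type $a$* if its minors of size $j$ generate $(a_1\cdots a_j)$ for all $j$. An alternating form $\beta$ of rank $2d$ has *type $a$* if the ideal $\mathrm{Pf}_j(\beta)$ of its Pfaffians of size $2j$ is $(a_1\cdots a_j)$ for all $j$. Let $\beta_a$ be the orthogonal sum of planes with $\beta_a(e_j,f_j)=a_j$, and put $J=\beta_{(1,\dots,1)}$.

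Suppose that a matrix, resp. a form, is invertible on the generic fibre and that its ideals of minors, resp. of Pfaffians, are invertible. Pivoting shows that Zariski locally it has a type $a$, unique up to units, and that it equals $\mathrm{diag}(a)$, resp. $\beta_a$, in suitable bases.

Fix $\tau\ge1$ such that all the parameters $t$ divide $\varpi^\tau$. A family $(a_1,\dots,a_\ell)$ of divisors of $\varpi^\tau$ is *ordered* if the ideals $(a_i,\varpi^v)$ and $(\varpi^ua_i,\varpi^va_j)$ are invertible for $0\le u,v\le\tau$. This means that locally one generator divides the other.

**Lemma 2.1.1.** *The scheme $B_\ell$ of ordered families is semi-stable. The conditions $a_i\mid a_j$ and $a_i\mid t$ are open on it. For any field $\kappa\supset k$, every $\kappa$-point of $B_\ell$ is conjugate to a $k$-point under the scaling action of $\mathbb G_m^\ell(\kappa)$.*

*Proof.* Locally, either $a_i\mid a_j$ or $a_i=ua_j$. In the second case, $a_i\mid a_j$ holds on a flat scheme exactly when $u$ is a unit there. The same applies to $t$, which proves openness.

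Locally there are integers $0\le v_i<\tau$ such that, after renumbering, the functions $a_i'=a_i/\varpi^{v_i}$ satisfy $1\mid a'_1\mid\dots\mid a'_\ell\mid\varpi$. The successive quotients identify the corresponding open subset with
$$\operatorname{Spec}O[x_0,\dots,x_\ell]/(x_0\cdots x_\ell-\varpi).$$
(This is the standard triangulation of a cube, cf. [KKMS].) The torus acts by all scalings of the $x_i$ with product $1$. At a $\kappa$-point one coordinate vanishes, so the others can be scaled to $0$ or $1$. $\square$

### 2.2. The unitary case

This paragraph applies to all the data defining $M$ at once. We omit the index of the datum.

Let $\omega_i\subset\Lambda_i$ be the universal subbundles on $M$, and put
$$Y_i=\Lambda_0+\omega_i\subset\Lambda_i .$$
This is a lattice, being an extension of $\Lambda_0/\omega_0$ by $\omega_i$. Like every lattice between $\Lambda_0$ and $\Lambda_i$, it has the form $Y_i'\oplus\mathcal O^{n-d_i}$ with $\mathcal O^{d_i}\subset Y'_i\subset t^{-1}\mathcal O^{d_i}$.

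Blow up the ideals of minors of all the maps $Y_i\to\Lambda_i$. The inclusion $Y_i'\subset t^{-1}\mathcal O^{d_i}$ then has locally a type $\mu_i=(\mu_{i1}\mid\dots\mid\mu_{id_i})$, whose terms divide $t$. Blow up further so that the family $\mu$ of all the $\mu_{ij}$, for all the data, is ordered. Call the result $M_1$.

All these ideals are $\mathcal K$-stable. They descend along the local model diagram and define a sequence of blow-ups $X_1\to X$.

Let $B\subset B_\ell$ be the open subscheme of ordered families $\mu$ with $\mu_{i1}\mid\dots\mid\mu_{id_i}\mid t$. Let $P$ be the $B$-scheme of chains of lattices $\Lambda_0=Y_0\subset\dots\subset Y_N$, each with a basis, such that $Y_i\subset\Lambda_i$ and $Y'_i\subset t^{-1}\mathcal O^{d_i}$ has type $\mu_i$.

**Proposition 2.2.1.** *The morphism $P\to B$ is smooth.*

*Proof.* Put $D_i=\mathrm{diag}(\mu_i)$. Let $P'\to P$ classify the matrices $\gamma_i\in\mathrm{GL}_{d_i}$ such that $Y'_i=t^{-1}\gamma_iD_i\mathcal O^{d_i}$. It is a Zariski torsor under the product of the groups
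$$\{\gamma\in\mathrm{GL}_{d_i}: D_i^{-1}\gamma D_i\text{ is integral}\}.$$
In the coordinates $u_i=\gamma_i^{-1}(\gamma_{i-1}\oplus1)\in\mathrm{GL}_{d_i}$, the condition $Y_{i-1}\subset Y_i$ says that
$$D_i^{-1}\,u_i\,(D_{i-1}\oplus t\cdot1)\quad\text{is integral.}$$

Since $\mu$ is ordered, each of these integrality conditions says, locally on $B$, that every matrix entry is divisible by a prescribed function. It therefore defines an open subset of an affine space over $B$. The bases of the $Y_i$ only add factors $\mathrm{GL}_n$. Thus $P'\to B$ is smooth and $P'\to P$ is smooth and surjective. $\square$

Let $M_1^{\rm rig}\to M_1$ be the torsor of generators of the ideals $(\mu_{ij})$ and of bases of the $Y_i$. For linear data, it is the open subscheme of the Grassmann bundle $\mathrm{Gr}(r,Y_N)$ over $P$ on which

$(*)$ the map $\Lambda_0\to Y_N/\omega_N$ is onto, and each $\omega_i:=\ker(Y_i\to Y_N/\omega_N)$ is a subbundle of $\Lambda_i$.

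Indeed, under $(*)$ the $\omega_i$ form a point of $M$ and $Y_i=\Lambda_0+\omega_i$. So if all the data are linear, $M_1$ and $X_1$ are semi-stable.

### 2.3. The symplectic case

We write the rest of the proof for one symplectic datum and any number of linear ones. For several symplectic data, replace the lattices, matrices and sections below by tuples, and the groups and the space $V$ by products. The schemes of matrices become fibre products over the scheme of ordered families.

Put $Y=Y_N$. The pairing between $Y'_N$ and $\langle f_1,\dots,f_{d_N}\rangle$ has matrix $D_N\gamma_N^{\top}$. Hence $\psi|_Y$ has type
$$\lambda=(\underbrace{1,\dots,1}_{g-b},\ \mu_{N1},\dots,\mu_{Nd_N},\ \underbrace{t,\dots,t}_{b-d_N}).$$
Let $\Omega$ be the $B$-scheme of alternating matrices of type $\lambda$.

**Lemma 2.3.1.** *The scheme $\Omega$ is smooth over $B$. The morphism $P\to\Omega$ given by the Gram matrix of $Y$ is smooth.*

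*Proof.* Let $\beta$ be the universal matrix. Locally some entry of $\beta/\lambda_1$ is a unit, say the entry $(1,2)$. On that open set we can write uniquely
$$\beta=u^{\top}(\beta_{(\epsilon\lambda_1)}\oplus\beta')\,u,\qquad u=\begin{pmatrix}1_2&*\\0&1\end{pmatrix},$$
where $\epsilon$ is a unit and $\beta'$ is an arbitrary form of type $(\lambda_2,\dots,\lambda_g)$. The first assertion follows by induction.

Locally on $\Omega$ we have $\beta=h^{\top}\beta_\lambda h$ for a morphism $h$ to $\mathrm{GL}_{2g}$. So the Lie algebra of $\mathrm{GL}_{2g}$ spans all the relative tangent spaces of $\Omega/B$. The morphism $P\to\Omega$ of smooth $B$-schemes is equivariant, so its differential is surjective. $\square$

On $M_1$, let $\omega^+\subset\omega_N[1/\varpi]$ be the $\psi$-dual of $Y/\omega_N$, and put
$$W=Y+\omega^+ .$$
This lattice is an extension of $Y/\omega_N$ by $\omega^+$. The form $\psi$ is integral on it, vanishes on $\omega^+$, and pairs $\omega^+$ perfectly with $W/\omega^+$. Thus $W$ is self-dual.

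The inclusion $Y\subset W$ descends to $X_1$, where $\psi$ takes values in a line bundle. Let $X_1^\square\to X_1$ classify generators of the ideals $(\mu_{ij})$, bases of $Y$, and bases of $W$ in which $\psi$ is a multiple of $J$. It is a Zariski torsor under
$$\mathbb G=\mathbb G_m^\ell\times\mathrm{GL}_{2g}\times\mathrm{GSp}_{2g}.$$

Let $\Sigma$ be the $B$-scheme of $2g\times2g$ matrices $A$ such that $A^{\top}JA$ has type $\lambda$. It is closed in $\Omega\times\mathrm{Mat}_{2g}$. The group $\mathbb G$ acts on it by $(\epsilon,h,\gamma)(\mu,A)=(\epsilon\mu,\gamma Ah^{-1})$. The matrix of $Y\subset W$ defines an equivariant morphism $\rho:X_1^\square\to\Sigma$.

**Reduction principle 2.3.2.** *The morphism $\rho$ is smooth.*

*Proof.* By the local model diagram we may replace $X_1$ by $M_1$. We may also add bases of all the other $Y_i$. By equivariance we may restrict to symplectic bases of $W$.

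A point of $P\times_\Omega\Sigma$ is a point of $P$ together with a self-dual lattice $W\supset Y$ and a symplectic basis of $W$. Choose in addition a Lagrangian subbundle $\omega^+\subset W$. Impose the open conditions that $Y\to W/\omega^+$ is onto and that its kernel $\omega_N$ satisfies $(*)$. Then $\omega^+$ is the dual of $Y/\omega_N$, and $W=Y+\omega^+$.

Our scheme is therefore open in the product of $P\times_\Omega\Sigma$ with a Lagrangian Grassmannian and with the Grassmannians of the linear data. It is smooth over $\Sigma$ by Lemma 2.3.1. $\square$

## 3. Factorization by general sections

### 3.1. Maps of corank one

Across a map of corank one, the types of two alternating forms interlace, as in a Gelfand–Tsetlin pattern. This makes the equations linear.

**Proposition 3.1.1.** *Let $\lambda'$ and $\lambda''$ be two types of length $g$ on a scheme $T$, whose terms are locally pairwise comparable for divisibility. Let $\beta$ be an alternating matrix of type $\lambda'$. Then the scheme of square matrices $C$, of corank at most one at every point, such that $C^{\top}\beta C$ has type $\lambda''$, is smooth over $T$.*

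*Proof.* We may assume $\beta=\beta_{\lambda'}$. Add a row to $C$ so as to obtain a split injection $\mathcal O^{2g}\to\mathcal O^{2g}\oplus\mathcal O$. The scheme of such rows is smooth and surjective over the scheme of matrices $C$.

The image of the injection is the kernel of the unimodular linear form $\Phi=(\phi_1,\dots,\phi_g,c)$ given by the maximal minors. Here $\phi_i$ is the pair of coordinates on $\langle e_i,f_i\rangle$. The injections with a given $\Phi$ form an $\mathrm{SL}_{2g}$-torsor. So it suffices to treat the scheme of those $\Phi$ for which $\beta\oplus0$ has type $\lambda''$ on $\ker\Phi$.

The $j$-th Pfaffian ideal of this restriction is generated by the coefficients of
$$\Phi\wedge\sum_{|S|=j}\ \bigwedge_{i\in S}\lambda'_i\,e_i^*\wedge f_i^* .$$
These are the products of $\prod_{i\in S}\lambda'_i$ with $c$ and with the entries of $\phi_l$ for $l\notin S$. The ideal is therefore $\lambda'_1\cdots\lambda'_jI_j$, where $I_g=(c)$ and, for $0\le j<g$,
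$$I_j=\Bigl(c,\quad \phi_i\ (i>j),\quad \frac{\lambda'_{j+1}}{\lambda'_i}\,\phi_i\ (i\le j)\Bigr).$$
Our condition reads $I_j=\delta_j\mathcal O$ for $0\le j\le g$, with $\delta_j=\prod_{i\le j}\lambda''_i/\lambda'_i$.

We have $I_j\subset I_{j-1}$, and $(\lambda'_{j+1}/\lambda'_j)I_{j-1}\subset I_j$ for $j<g$. The condition thus forces
$$\lambda'_1\mid\lambda''_1\mid\lambda'_2\mid\lambda''_2\mid\dots\mid\lambda'_g\mid\lambda''_g .$$
As in Lemma 2.1.1, this defines an open subset of $T$, and we restrict to it.

There the inclusions $I_j\subset(\delta_j)$ hold for all $j$ if and only if
$$\delta_g\mid c\quad\text{and}\quad\delta_{i-1}\mid\phi_i\ \text{ for all } i .$$
Necessity holds because $c\in I_g$ and the entries of $\phi_i$ lie in $I_{i-1}$. Sufficiency holds because $\delta_j\mid\delta_{i-1}$ for $i>j$, while $\delta_j/\delta_{i-1}$ divides $\lambda'_{j+1}/\lambda'_i$ for $i\le j$.

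The inclusions therefore define $\mathbb A_T^{2g+1}$. The equalities define an open subset of it. $\square$

### 3.2. Orbits in the special fibre

Generic smoothness fails in characteristic $p$. The following rationality statement replaces it. Call a $k$-point of $\Sigma$ *standard* if its image in $\Omega$ lies on the section $\beta_\lambda$.

**Lemma 3.2.1.** *Let $\kappa\supset k$ be any field.*

*a) Every $\kappa$-point of $\Sigma$ is $\mathbb G(\kappa)$-conjugate to a standard point.*

*b) Let $\xi$ be a standard point, with matrix $A$ and stabilizer $H$. Every flag in $\ker A\otimes\kappa$ is $H(\kappa)$-conjugate to a flag defined over $k$.*

*Proof.* By Lemma 2.1.1 and pivoting, we may assume that the point lies over a $k$-point $\bar\mu$ of $B$ and over the section $\beta_\lambda$.

Cut $\{1,\dots,g\}$ into intervals, with a break after $j$ whenever $\lambda_{j+1}/\lambda_j$ vanishes at $\bar\mu$. This gives a decomposition $k^{2g}=U_1\oplus U_2\oplus\cdots$. Each $U_a$ carries the symplectic form $\beta_\lambda/\lambda_j$, where $j$ is the first index of its interval. Let $\Pi$ be the group preserving the filtration by the subspaces $U_a\oplus U_{a+1}\oplus\cdots$ and the forms on its graded pieces.

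Over $B$, the section $\beta_\lambda$ is fixed by the groups $\mathrm{SL}(\langle e_j,f_j\rangle)$ and by the transformations
$$e_j\mapsto e_j+ce_l,\qquad f_l\mapsto f_l-c\,(\lambda_l/\lambda_j)f_j\qquad(j<l).$$
Their specializations at $\bar\mu$ generate $\Pi(\kappa)$. Indeed, after conjugation by the $\mathrm{SL}_2$'s they give all root subgroups of the $\mathrm{Sp}(U_a)$ and all elementary matrices of the unipotent radical. So $\Pi(\kappa)$ fixes our point of $\Omega$.

Every complete flag of $\kappa^{2g}$ is $\Pi(\kappa)$-conjugate to a flag defined over $k$. To see this, choose a splitting of the filtration that is compatible with the flag, and move it to the standard splitting by the unipotent radical. In each $U_a$, the induced flag is spanned by a symplectic basis in some order. For this, take $v$ in its first step, take $v'$ not orthogonal to $v$ in the smallest possible step, and continue in $\langle v,v'\rangle^\perp$.

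The same splitting argument and Witt's theorem show that, over any field, the $\Pi$-orbit of a subspace is determined by the dimensions of its graded pieces and the ranks of the forms on them.

For (a), we may now assume that $\ker A$ is defined over $k$. Then $A$ is an isometric embedding of an alternating space defined over $k$ into $(\kappa^{2g},J)$. By Witt's theorem it is $\mathrm{Sp}_{2g}(\kappa)$-conjugate to an embedding defined over $k$.

For (b), choose $h\in\Pi(\kappa)$ carrying the flag and $\ker A$ to subspaces defined over $k$. By the description of the orbits of subspaces, we can multiply $h$ by an element of $\Pi(k)$ so that it preserves $\ker A$. Witt's theorem then gives $\gamma\in\mathrm{Sp}_{2g}(\kappa)$ with $\gamma Ah^{-1}=A$. Thus $(1,h,\gamma)\in H(\kappa)$. $\square$

Fix a standard point $\xi$ and an integer $m$. Let $R$ be the space of row vectors of length $2g$, and put $V=R^m$. For $c=(c_1,\dots,c_m)\in V$, let $R_j(c)$ be the span of $c_1,\dots,c_j$ and the rows of $A$. The group $H$ acts on $V$ by $c\mapsto ch^{-1}$. Put
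$$\mathcal D_c=\mathrm{Lie}(H)\cdot c+\bigoplus_jR_j(c)\subset V .$$

**Corollary 3.2.2.** *The affine space $V$ is a finite union of smooth locally closed subvarieties $\Xi$ such that $T_c\Xi\subset\mathcal D_c$ for all $c\in\Xi$. Moreover $\mathcal D_c=V$ for some $c\in V(k)$.*

*Proof.* Consider the group of substitutions $c_j\mapsto\sum_{i\le j}u_{ji}c_i+v_jA$, with $u_{jj}$ invertible and $v_j\in R$. Let $H'$ be its semi-direct product with $H$. Then $\mathcal D_c=\mathrm{Lie}(H')\cdot c$.

Over any field, two tuples with the same flag $R_\bullet(c)$ differ by such a substitution. The annihilator of $R_\bullet(c)$ is a flag in $\ker A$. By Lemma 3.2.1(b), every $\kappa$-point of $V$ is therefore $H'(\kappa)$-conjugate to a $k$-point $c^0$.

Apply this to the generic point of an irreducible subvariety. On a smooth dense open subset $\Xi$, the inclusion into $V$ factors through the orbit map of $c^0$. This gives $T_c\Xi\subset\mathcal D_c$, and noetherian induction proves the first assertion. Taking the subvariety to be $V$ gives $\mathcal D_{c^0}=V$. $\square$

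### 3.3. A Bertini theorem

Let $\mathcal L$ be a line bundle on $X_1$, and let $s=(s_1,\dots,s_m)$ be sections of $Y^\vee\otimes\mathcal L$. Where $\mathcal L$ is trivialized, the $s_j$ become row vectors of functions on $X_1^\square$.

Call $s$ *transverse* at a point $y$ of the special fibre of $X_1^\square$ if $ds$ induces a surjection
$$\ker(d\rho_y)\longrightarrow\bigoplus_{j=1}^mR/R_j .$$
Here $R_j$ is spanned by $s_1(y),\dots,s_j(y)$ and the rows of $A(y)$.

**Proposition 3.3.1.** *For every $m$ there are $\mathcal L$ and $s$ such that every closed point of the special fibre of $X_1$ has a lift to $X_1^\square$ at which $s$ is transverse.*

*Proof.* Embed $X_1$ in $\mathbb P^w_O$. Let $\mathcal F$ be a twist of $(Y^\vee)^m$ that is generated by finitely many global sections $\varepsilon_i$. Let $\nu=\dim V$ be its rank.

*Step 1: the jets to avoid.* Partition the special fibre into finitely many smooth irreducible affine subvarieties $Z$ with the following properties.

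– There is a section $\sigma:Z\to X_1^\square$ such that $\rho\circ\sigma$ is constant, equal to a standard point $\xi$.

– $Z$ lies in a standard chart of $\mathbb P^w$, and $a=\dim Z$ of the affine coordinates, say $u_1,\dots,u_a$, are étale coordinates on $Z$.

– Some of the $\varepsilon_i$, say $\varepsilon_1,\dots,\varepsilon_\nu$, form a basis of $\mathcal F|_Z$.

This is possible because each property holds on a dense open subset of any irreducible subvariety. For the first, apply Lemma 3.2.1(a) to the function field.

The section $\sigma$ and the chart identify each $\mathcal F(d)|_Z$ with the trivial bundle with fibre $V$. In its bundle of $1$-jets, consider the closed subset
$$\Theta=\{(z,\ c\in V,\ \alpha:T_zZ\to V):\ \operatorname{im}\alpha+\mathcal D_c\ne V\}.$$
The fibre $\rho^{-1}(\xi)$ contains $\sigma(Z)$ and is $H$-stable, and $s$ is $H$-equivariant. So $s$ is transverse at $\sigma(z)$ whenever the jet of $s|_Z$ at $z$ lies outside $\Theta$. Otherwise we call $z$ *bad*.

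Let $\Xi$ be a stratum of Corollary 3.2.2, of codimension $e$. For a jet in $\Theta$ with $c\in\Xi$, we have $e\ge1$ and $T_zZ\to V/T_c\Xi$ is not onto. Such jets have codimension at least $e+\max(0,a-e+1)\ge a+1$. Hence
$$\dim\Theta<\nu(a+1).\tag{1}$$
By the last assertion of Corollary 3.2.2, at each closed point $z$ some $k(z)$-rational jet lies outside $\Theta$.

We now follow Poonen's closed point sieve ([P]). Take $s=\sum\varphi_i\varepsilon_i$, where the $\varphi_i$ are independent uniformly random forms of degree $d$ over $k$. We show that for large $d$ there is, with positive probability, no bad closed point. Lifting the $\varphi_i$ to $O$ then proves the proposition.

Put $q=\#k$. We use the following fact: in a finite quotient $C$ of a polynomial ring, the polynomials of degree at most $d$ span a subspace of dimension at least $\min(d+1,\dim_kC)$. It holds because these subspaces increase strictly with $d$ until they fill $C$.

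*Step 2: points of degree at most $d/(w+1)$.* Let $\pi_z<1$ be the proportion of the $k(z)$-rational jets at $z$ that lie in $\Theta$. By (1),
$$\sum_{z\in Z,\ \deg z=\delta}\pi_z\ \le\ \#\Theta(\mathbb F_{q^\delta})\,q^{-\delta\nu(a+1)}=O(q^{-\delta}).$$
So the product $\pi=\prod_z(1-\pi_z)$ over all strata is positive. Choose $\delta_0$ with $\sum_{\deg z>\delta_0}\pi_z<\pi/2$.

For large $d$, the jets of $s$ at the finitely many points of degree at most $\delta_0$ are independent and uniform. The jet at each point of degree at most $d/(w+1)$ is uniform, by the fact above. So with probability at least $\pi/2$, none of these points is bad.

*Step 3: the other points.* Call them *high*, and fix $Z$. For $i\le\nu$, add to the dehomogenized $\varphi_i$ the polynomial
$$\theta_{i0}^p+\sum_{l=1}^au_l\,\theta_{il}^p,$$
where the $\theta_{il}$ are independent random polynomials of degree at most $d'=\lfloor(d-1)/p\rfloor$. This does not change the distribution of $s$. Fix the original $\varphi_i$.

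Let $s^{(i)}$ be the components of $s$ in the basis $\varepsilon_1,\dots,\varepsilon_\nu$. The graph of the jet of $s$ is given by the $\nu(a+1)$ equations
$$y_{il}=\partial s^{(i)}/\partial u_l\quad(l\ge1),\qquad y_{i0}=s^{(i)} .$$
Choose the $\theta_{il}$ one at a time, those with $l\ge1$ first. After each choice, cut $\Theta$ by the corresponding equation. That equation says that $\theta_{il}^p$ equals a function already determined.

The equations have degree $O(d)$ in a fixed affine embedding of $\Theta$. By Bézout's theorem, each partial intersection has $O(d^{\nu(a+1)})$ irreducible components. Suppose that a component contains a closed point above a high point $z$. The next equation vanishes at that point for at most one value of $\theta_{il}(z)$, hence with probability at most $q^{-\min(d'+1,\,d/(w+1))}$.

So, with probability tending to $1$, every cut lowers the maximal dimension of the components containing such a point. By (1), none is left after the last cut. Thus the probability that some high point is bad tends to $0$. $\square$

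### 3.4. Proof of Theorem B

Take $m$ larger than the relative dimension of $\rho$ at every point, and take $s$ as in Proposition 3.3.1. Let $\mathcal E_j\subset Y^\vee$ be the subsheaf generated by $W^\vee$ and by $s_1,\dots,s_j$.

We have $\mathcal E_m=Y^\vee$. This is clear on the generic fibre. At a transverse point, $R_m\ne R$ would force $\dim\bigoplus_jR/R_j\ge m>\dim\ker d\rho$, which is impossible.

Define $X_2\to X_1$ by three series of blow-ups.

1. Blow up the zeroth Fitting ideals of the $Y^\vee/\mathcal E_j$. By Cramer's rule, this is the universal way to make the images of the $\mathcal E_j$ in $Y^\vee$ locally free. Their duals form a chain of lattices
$$W=W_0\supset W_1\supset\dots\supset W_m=Y .$$

2. Blow up the Pfaffian ideals of the forms $\psi|_{W_j}$. These forms acquire types $\lambda^{(j)}$, with $\lambda^{(0)}=(1,\dots,1)$ and $\lambda^{(m)}=\lambda$. All their terms divide $t$, since the $\psi$-duals satisfy $tW_j^{\#}\subset tY^{\#}\subset Y\subset W_j$.

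3. Blow up so that the family $(\mu,\lambda^{(1)},\dots,\lambda^{(m-1)})$ is ordered.

We show that $X_2$ is semi-stable. Let $B'$ be the scheme of ordered families $(\mu,\lambda^{(1)},\dots,\lambda^{(m-1)})$ in which $\mu\in B$ and each $\lambda^{(j)}$ is a chain of divisors. It is semi-stable by Lemma 2.1.1.

Let $\Sigma'$ be the $B'$-scheme of matrices $A_1,\dots,A_m$ of corank at most one such that
$$(A_1\cdots A_j)^{\top}J\,(A_1\cdots A_j)\ \text{ has type }\lambda^{(j)}\qquad(1\le j\le m).$$
By Proposition 3.1.1, applied $m$ times, $\Sigma'$ is smooth over $B'$. It maps to $\Sigma$ by $A=A_1\cdots A_m$.

Let $x$ be a closed point of the special fibre of $X_1$, and let $y$ be a transverse lift. Shrink $X_1$ around $x$ so that $\mathcal L$ is trivialized. Let $X_2^\square$ be the torsor over $X_2\times_{X_1}X_1^\square$ of bases of $W_1,\dots,W_{m-1}$ and of representatives of their types.

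Let $A_j$ be the matrix of $W_j\subset W_{j-1}$. The rows of $A_{j+1}\cdots A_m$ form a basis of $W_j^\vee\subset Y^\vee$. So the relation $W_j^\vee=W_{j-1}^\vee+\mathcal Os_j$ says that there is a row vector $v_j$, necessarily unique, with
$$s_j=v_j\,A_{j+1}\cdots A_m,\qquad \operatorname{rank}\begin{pmatrix}A_j\\ v_j\end{pmatrix}=2g\ \text{ everywhere}.\tag{2}$$
Hence $X_2^\square$ is the flat closure of the locally closed subscheme defined by (2) in
$$(X_1^\square\times_\Sigma\Sigma')\times\mathbb A^{2gm}.$$

By 2.3.2, this ambient scheme is smooth over $\Sigma'$. Its relative tangent space is $\ker d\rho\oplus R^m$. The relative differential of the equations (2) is
$$(\eta,\dot v)\longmapsto\bigl(ds_j(\eta)-\dot v_jA_{j+1}\cdots A_m\bigr)_j .$$
At a solution above $y$, induction on $j$ using (2) shows that the rows of $A_{j+1}\cdots A_m$ span $R_j$. The differential is therefore surjective, by transversality.

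So the subscheme defined by (2) is smooth over $\Sigma'$ at all points above $y$. In particular it is flat there and agrees with $X_2^\square$. Thus $X_2^\square$ is smooth over $B'$ at these points.

Zariski locally, $X_2^\square$ is the product of $X_2$ with a smooth group scheme with connected fibres. It follows that $X_2$ is semi-stable near every point above $x$. These neighbourhoods cover the special fibre, and the generic fibre is smooth. $\square$

## 4. Complements and remarks

### 4.1. Equivariance

In the unitary case, the resolution $X_1$ is canonical and comes from the equivariant resolution $M_1$. The same holds for a symplectic datum with $d_N=b$, which includes all the levels of [Ge 2].

Indeed, $\Lambda_N$ is then self-dual. Locally on $P$ it has a symplectic basis in which $Y=\langle\lambda_je_j,f_j\rangle$. The scheme $M_1^{\rm rig}$ is open in the scheme of Lagrangian subbundles of $\Lambda_N$ contained in $Y$. After exchanging $e_j$ and $\pm f_j$ for some $j$ with $\lambda_j$ invertible, such a subbundle is locally the graph of a symmetric matrix $(x_{jl})$ over $\langle f_1,\dots,f_g\rangle$. The condition is $\lambda_{\max(j,l)}\mid x_{jl}$, which defines an affine space over $P$.

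In general, equivariance is impossible.

**Proposition 4.1.1.** *Take $g=2$, $b=1$, $N=0$ and $t=\varpi$. No semi-stable resolution of $M$ is an isomorphism over the smooth locus. In particular, none is equivariant under the paramodular group scheme.*

*Proof.* In Plücker coordinates, $M$ is the regular quadric $xy-zw=\varpi v^2$. It is smooth outside the vertex of its special fibre, where it is not semi-stable. By van der Waerden's purity theorem, a non-trivial resolution that is an isomorphism elsewhere has a divisor above the vertex. The function $\varpi=(xy-zw)/v^2$ vanishes to order at least two along it.

An equivariant resolution is an isomorphism over a stable open set containing the generic point of the special fibre. The complement of the vertex in that fibre is a single orbit, which gives the second assertion. $\square$

### 4.2. The field of semi-stable reduction

Let $F$ be a finite étale $\mathbb Q_p$-algebra. Let $M_F$ be the flat local model of [PR] for $\mathrm{Res}_{F/\mathbb Q_p}\mathrm{GSp}_{2g}$ and an arbitrary parahoric. Let $X$ be a quasi-projective $\mathbb Z_p$-scheme with a diagram $X\leftarrow\mathcal T\to M_F$, for instance a Hilbert–Siegel modular scheme.

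**Theorem 4.2.1.** *Let $L/\mathbb Q_p$ be finite, and consider the following conditions.*

*(i) The algebra $F\otimes L$ is unramified over $L$.*

*(ii) The scheme $X\otimes\mathcal O_{L'}$ has a semi-stable resolution for some finite unramified extension $L'/L$.*

*(iii) The inertia group of $L$ acts unipotently on the stalks of the $\ell$-adic nearby cycles of $X$.*

*Then (i)$\Rightarrow$(ii)$\Rightarrow$(iii), and one can take $L'=L$ if $L$ splits $F$. If $\mathcal T\to M_F$ is surjective, the three conditions are equivalent.*

*Proof.* For (i)$\Rightarrow$(ii), we may assume that $L$ splits $F$. Pappas and Rapoport ([PR]) construct an equivariant resolution $M^{\rm spl}\to M_F\otimes\mathcal O_L$, which is a twisted product of local models. This means that $M^{\rm spl}$ carries, functorially, one polarized chain of vector bundles for each embedding $\varphi:F\to L$, and that the torsor of trivializations of these chains maps smoothly and equivariantly to $\prod_\varphi M_\varphi$. Here $M_\varphi$ is the local model of a symplectic datum whose parameter $t$ is the image under $\varphi$ of a uniformizer.

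By descent, the corresponding resolution of $X\otimes\mathcal O_L$ has a local model diagram in the sense of section 1. Theorem B applies to it.

Inertia acts unipotently on the nearby cycles of a semi-stable scheme, and nearby cycles commute with proper direct images. This gives (ii)$\Rightarrow$(iii).

Finally, assume (iii) and surjectivity. By smooth base change, inertia acts unipotently on the nearby cycles of $M_F$, hence on $H^2(M_{F,\bar L},\mathbb Q_\ell(1))$. This group is the permutation representation on the embeddings of $F$. Inertia therefore fixes these embeddings, which is (i). $\square$

The proof of (i)$\Rightarrow$(ii) also applies to $\mathrm{Res}_{F/\mathbb Q_p}\mathrm{GL}_n$, with $L$ containing the reflex field, and to products of groups of the two kinds.

### 4.3. A counterexample

One might expect a semi-stable resolution over an unramified base whenever $G$ is split at $p$ and the level is parahoric. This is false, even when the arithmetic group acts freely. Let $\breve{\mathbb Z}_p$ be the ring of Witt vectors of $\bar{\mathbb F}_p$.

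**Theorem 4.3.1.** *Let $p\equiv\pm3\pmod 8$. There is a congruence subgroup $\Gamma$ of $\mathrm{Sp}_4\times\mathrm{SL}_2\times\mathrm{SL}_2$, parahoric at $p$ and acting freely modulo its centre, with the following property. The coarse modular model $X$ over $\breve{\mathbb Z}_p$ of the connected Shimura variety of level $\Gamma$ has no semi-stable resolution, although an étale cover of $X$ of degree four has one.*

*Proof.* Let $S$ be a connected component, over $\breve{\mathbb Z}_p$, of the paramodular threefold with full level $8$. By [Y 1,2], the non-smooth points of $S$ correspond to the polarized superspecial surfaces $(\mathcal A,\theta)$ with $\ker\theta\simeq\alpha_p^2$, and
$$\sum_{(\mathcal A,\theta)}\frac1{\#\mathrm{Aut}(\mathcal A,\theta)}=\frac{p^2-1}{5760}.$$
The right side has $2$-adic valuation $-4$. So one of these groups has a Sylow $2$-subgroup of order at least $16$.

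This subgroup acts faithfully on the de Rham homology $\mathcal H$. Since $\mathcal A$ is superspecial, Frobenius identifies $\mathcal H/\omega$ semi-linearly with the Hodge plane $\omega$, so the action on $\omega$ is faithful too. At the vertex of the quadric in 4.1, $\omega$ is the radical of $\psi$ and carries the symplectic form $\psi/p$.

Our subgroup thus embeds in $\mathrm{SL}_2(\bar{\mathbb F}_p)$. It is not cyclic, because an abelian surface has no automorphism of order $16$. So it is generalized quaternion and contains the quaternion group $Q_8$, with centre $\pm1$.

The group $\Delta=Q_8/\pm1\simeq(\mathbb Z/2)^2$ acts on $S$ through the level structure and fixes a non-smooth point $x$. The tangent space $\mathrm{Hom}(\omega,\mathcal H/\omega)$ is a tensor product of two irreducible two-dimensional representations of $Q_8$. It is therefore the sum of the four characters of $\Delta$. The initial form of $p$ at $x$ is a non-degenerate invariant quadratic form, so it is diagonal in an eigenbasis.

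Let $C$ be a connected component of the open modular curve of full level $8$. The involution $\left(\begin{smallmatrix}1&4\\0&1\end{smallmatrix}\right)$ acts freely on $C$ and fixes a cusp. Let the two factors of $\Delta$ act by this involution on the two factors of $C\times C$, and put
$$X=(S\times C\times C)/\Delta .$$
This is the model attached to a group $\Gamma$ as in the statement. Its étale cover $S\times C\times C$ has a semi-stable resolution by Theorem A.

Let $\mathcal R$ be the local ring of $X$ at the generic point of the image of $x\times C\times C$, and let $\kappa$ be its residue field. The ring $\mathcal R$ is regular of dimension four. The initial form of $p$ in it is $Q\simeq\langle1,u,v,uv\rangle$, where $\sqrt u$ and $\sqrt v$ generate the two double covers. The functions $u$ and $v$ have odd order at cusps of the two different factors. So $Q$ is anisotropic over $\kappa$, by Springer's theorem.

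We conclude by an argument of Lang–Nishimura type. A regular system of parameters of a regular local ring defines a lexicographic valuation that dominates the ring and has the same residue field. The values of the parameters form a basis of its value group.

Suppose that $\widetilde X\to X$ is a semi-stable resolution. The centre on $\widetilde X$ of such a valuation of $\mathcal R$ is a point $z$ with residue field $\kappa$. At $z$, the element $p$ is a unit times a non-empty product of distinct regular parameters. We obtain a valuation $\mathrm{val}$ dominating $\mathcal R$, with residue field $\kappa$, such that $\mathrm{val}(p)$ is not divisible by two.

Now choose, in a regular system of parameters of $\mathcal R$, an element $x_0$ of smallest valuation. The residue of $p/x_0^2$ is a value of $Q$ at a non-zero vector of $\kappa^4$, so it is non-zero. Hence $\mathrm{val}(p)=2\,\mathrm{val}(x_0)$, a contradiction. $\square$

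*Remarks.* 1) Theorem 4.3.1 concerns strict normal crossings, and its level is not neat.

2) We do not know whether Theorem A extends to orthogonal Shimura varieties with sufficiently small $K^p$. Ramified unitary groups and toroidal compactifications are not treated here.
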